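\documentclass{article}

\usepackage{amsthm,amsfonts,amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cp}[1]{\C P^{#1}}
\newcommand{\rp}[1]{\R P^{#1}}
\newcommand{\sch}[1]{\langle #1 \rangle}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Remark}[Proposition]{Remark}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Theorem}{Theorem}
\newtheorem{Conjecture}{Conjecture}
\newtheorem{Question}{Question}

\begin{document}

\title{Non-maximal real schemes of type I}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
In 1978, Rokhlin conjectured that the real scheme of a plane curve forces the curve to be dividing exactly when it is not a part of a larger real scheme of the same degree. One implication was refuted by Shustin in 1985. We refute the other one, in every even degree from $8$ on. We also show that, in even degree, it becomes true when the hypothesis is made on the double of the scheme.
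\end{abstract}

\footnote{{\bf MSC-2020 Classification:} 14P25, 14H50}

\section{Introduction}

The real part of a smooth real plane curve is a union of disjoint circles in $\rp{2}$. Their arrangement up to isotopy is the real scheme of the curve, and the first part of Hilbert's sixteenth problem asks which schemes occur in a given degree. The same circles also lie on the Riemann surface of the curve. The curve is of type I if they disconnect it, and of type II otherwise.

Some schemes are realized in a given degree only by curves of type I. They are called schemes of type I. The first examples are the schemes with the largest number of circles allowed by Harnack's inequality, and the nests of the largest depth allowed by B\'ezout's theorem. In both cases, there is no room for another circle. Rokhlin conjectured that this is the general rule: a scheme should be of type I if and only if it is maximal, that is, not a part of a larger real scheme of the same degree (\cite[\S 3.9]{Ro}). He traced the idea back to a remark of Klein (\cite{Kl}).

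The conjecture holds in degree at most $6$ (\cite{Ro}). In degree $8$, Shustin found maximal schemes which are not of type I (\cite{Sh}). The other implication is the one that would give restrictions in Hilbert's problem, since a single scheme of type I would rule out all its enlargements. It is examined at length by Gabard in \cite{Ga1} and \cite{Ga2} as Rokhlin's maximality conjecture. To our knowledge, it had remained undecided. We show that it is false.

\begin{Theorem}
In every even degree $d\geq 8$, there is a real scheme of type I which is not maximal.
\end{Theorem}

In degree $8$, our example is the scheme $\sch{15\sqcup 1\sch{4}}$, which is a part of the scheme $\sch{13\sqcup 1\sch{3}\sqcup 1\sch{4}}$. The type is forced by a congruence of Kharlamov and Marin. The classical congruences prevent such a scheme from gaining empty ovals. However, a new oval drawn around some of the old ones changes their parity, and the obstruction disappears. The theorem thus concerns maximality as Rokhlin defined it. It does not decide the weaker statement in which only empty ovals may be added (see \S\ref{sec:conj}).

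Rokhlin's implication can be repaired. The double of a scheme of even degree $d$ is obtained by replacing each oval with two parallel copies. It is a scheme of degree $2d$.

\begin{Theorem}
A real scheme of even degree whose double is of type I is maximal.
\end{Theorem}

\setcounter{Theorem}{0}

The two theorems together show that the double of a scheme of type I need not be of type I. This answers in the negative a question on satellites raised in \cite{Ga1}.

The tools are classical. For the first theorem, we modify Harnack's construction (\cite{Ha}) so as to keep a singular point with three tangent branches, and we use Viro's smoothings of this point (\cite{Vi90}). The additional non-empty oval is produced by moving the base of Harnack's construction at one step, in the spirit of Wiman (\cite{Wi}). For the second theorem, we perturb the square of the equation of a curve. A residue argument shows that each oval can be either doubled or erased, independently of the others.

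In section \ref{sec:set}, we fix the terminology and give precise statements. Section \ref{sec:patch} collects what we need from patchworking. The curves of Theorem \ref{thm:main1} are built in section \ref{sec:harnack}, and the doubling construction is described in section \ref{sec:double}. We prove both theorems in section \ref{sec:proofs}, which ends with the questions that they leave open.

\setcounter{tocdepth}{2}
\tableofcontents

\section{Setting and statements}\label{sec:set}

\subsection{Setting}\label{sec:setting}

Let $C\subset\cp{2}$ be a smooth curve of even degree $d=2k$ defined over $\R$. Each component of its real part $\R C$ bounds a disc in $\rp{2}$ and is called an oval. An oval is empty if its disc contains no other oval. It is even (respectively odd) if it lies inside an even (respectively odd) number of other ovals. We denote by $p$ and $n$ the numbers of even and odd ovals. Harnack's inequality reads
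\[
p+n\leq M:=2k^2-3k+2.
\]

\begin{Definition}
A real scheme is an isotopy class of finite unions of disjoint embedded circles in $\rp{2}$. It is a scheme of degree $d$ if it is realized by the real part of a smooth real curve of degree $d$.

The curve $C$ is of type I if $C\setminus\R C$ is disconnected, and of type II otherwise. A scheme of degree $d$ is of type I if all the curves of degree $d$ which realize it are of type I.
\end{Definition}

We use Viro's notation. An integer $\alpha$ stands for $\alpha$ empty ovals, the symbol $1\sch{S}$ for an oval surrounding the arrangement $S$, and $\sqcup$ for arrangements placed side by side.

A region of a real curve, smooth or not, is a connected component of the complement of its real part in $\rp{2}$. Two regions are adjacent if their boundaries share an arc. For a smooth curve of even degree, the adjacency graph is a tree whose edges are the ovals, and exactly one region is non-orientable. This tree, rooted at the non-orientable region, determines the real scheme.

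\begin{Definition}
A scheme $S$ is a part of a scheme $S'$ if it is obtained by erasing some of the circles of $S'$. It is a proper part if at least one circle is erased. A scheme of degree $d$ is maximal if it is not a proper part of a scheme of degree $d$.
\end{Definition}

The implication that we study is the following.

\begin{Conjecture}[\cite{Ro}, \S 3.9]\label{conj:rokhlin}
Every real scheme of type I is maximal.
\end{Conjecture}

\subsection{Congruences and type}

When the number of ovals is close to $M$, the difference $p-n$ is constrained. The three statements below are due respectively to Gudkov and Rokhlin, to Gudkov, Krakhnov and Kharlamov, and to Kharlamov and Marin (\cite{Ma}).

\begin{Proposition}[see \cite{Vi86} or \cite{DK}]\label{prop:cong}
Let $C$ be a smooth real curve of degree $2k$.
\begin{enumerate}
\item If $p+n=M$, then $p-n\equiv k^2 \pmod 8$.
\item If $p+n=M-1$, then $p-n\equiv k^2\pm1 \pmod 8$.
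\item If $p+n=M-2$ and $p-n\equiv k^2+4 \pmod 8$, then $C$ is of type I.
\end{enumerate}
\end{Proposition}

The hypotheses of the third statement involve only the degree and the real scheme. Hence any scheme of degree $2k$ satisfying them is of type I.

\subsection{Main results}

For $k\geq 4$, we set
\[
a=\frac{3k(k-1)}{2},\qquad b=\frac{(k-1)(k-2)}{2}.
\]
Harnack's curve of degree $2k$ has the scheme $\sch{a\sqcup 1\sch{b}}$, and we have
\begin{equation}\label{eq:ab}
a+1+b=M,\qquad a+1-b=k^2.
\end{equation}

\begin{Theorem}\label{thm:main1}
For every $k\geq 4$,
\[
S_k=\sch{(a-3)\sqcup 1\sch{b+1}}
\quad\text{and}\quad
S'_k=\sch{(a-5)\sqcup 1\sch{3}\sqcup 1\sch{b+1}}
\]
are schemes of degree $2k$. The scheme $S_k$ is of type I and is a proper part of $S'_k$.
\end{Theorem}

Thus, Conjecture \ref{conj:rokhlin} holds in an even degree $d$ if and only if $d\leq 6$.

If $S$ is a scheme made of ovals, we denote by $2S$ its double, that is, the scheme of the boundary of a tubular neighborhood of these ovals.

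\begin{Theorem}\label{thm:main2}
Let $d$ be even and let $S$ be a proper part of a scheme of degree $d$. Then $2S$ is realized by a curve of degree $2d$ and of type II. In particular, a scheme of degree $d$ whose double is of type I is maximal.
\end{Theorem}

\begin{Corollary}\label{cor:sat}
For every $k\geq 4$, the double of the type I scheme $S_k$ is realized in degree $4k$ by curves of both types.
\end{Corollary}

\section{Patchworking tools}\label{sec:patch}

\subsection{Bricks}

Fix $d=2k\geq 8$. Put $m_i=0$ for $0\leq i\leq d-3$ and
\[
m_{d-2}=2,\qquad m_{d-1}=4,\qquad m_d=6.
\]
For $0\leq i\leq d$, let $u_i\in\R[x]$ be a monic polynomial of degree $i$ which vanishes to order exactly $m_i$ at $0$. We assume that its non-zero roots are real and simple, and that $u_i$ and $u_{i+1}$ have no common non-zero root. For $t>0$, consider
\begin{equation}\label{eq:ft}
f_t(x,y)=\sum_{i=0}^{d}t^{i^2}\,u_i(x)\,y^{d-i}.
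\end{equation}
Its Newton polygon $\Delta$ has vertices $(6,0)$, $(d,0)$, $(0,d)$ and $(0,3)$. When $t$ is small and $|y|=t^{2i}$, the term of index $i$ dominates away from the roots of $u_i$. This leads to the following description of the regions.

\begin{Definition}\label{def:brick}
A brick in the row $i$ is a triple $(i,I,\epsilon)$, where $I$ is a component of $\R\setminus u_i^{-1}(0)$ and $\epsilon=\pm$. It is upper if $\epsilon=+$ and lower if $\epsilon=-$. Its sign is the sign of $\epsilon^i u_i$ on $I$.

The bricks $(i,I,\epsilon)$ and $(i+1,I',\epsilon)$ are neighbors if $I\cap I'\neq\emptyset$. Two bricks are linked in each of the following cases:
\begin{enumerate}
\item they are neighbors and have the same sign;
\item they are $(d,I,+)$ and $(d,I,-)$;
\item they are $(i,I,\epsilon)$ and $(i,I',-\epsilon)$, where $I$ is unbounded on the right and $I'$ is unbounded on the left.
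\end{enumerate}
A class of bricks is a class for the equivalence relation generated by the links.
\end{Definition}

\begin{Proposition}\label{prop:brick}
For $t>0$ small enough, the projective curve $A$ defined by $f_t$ is smooth away from the origin, and its regions are in bijection with the classes of bricks. Moreover, the following holds.
\begin{enumerate}
\item Two distinct regions are adjacent if and only if their classes contain a pair of neighbors.
\item A link corresponds to a path in the associated region. This path crosses the line at infinity once for a link of the third kind, and avoids it otherwise.
\item Let $\delta,\epsilon\in\{\pm\}$ and consider the four bricks $(i,I,\epsilon)$, $i=d,\ldots,d-3$, such that $I$ contains the small numbers of sign $\delta$. Follow a small circle around the origin in the quadrant $\{\delta x>0,\ \epsilon y>0\}$, from the $x$-axis to the $y$-axis. It visits the regions of these bricks in this order, and crosses $\R A$ once at each change of sign.
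\end{enumerate}
\end{Proposition}

\begin{proof}
Since $i\mapsto i^2$ is strictly convex, the exponents of $t$ in \eqref{eq:ft} induce the subdivision of $\Delta$ into horizontal strips of height $1$. The truncation to the strip between the rows $i$ and $i+1$ is
\[
y^{d-i-1}\big(u_i(x)\,y+u_{i+1}(x)\big).
\]
In $(\C^\ast)^2$, it defines the graph of $-u_{i+1}/u_i$, which is smooth. The truncations to the horizontal sides have simple non-zero roots, and the other sides are primitive. Hence Viro's patchworking theorem applies (see \cite{Vi90} and \cite{Vi06}).

It states that, for small $t$, the curve $f_t=0$ is smooth in the torus and transverse to the toric divisors, so that $A$ is smooth away from the origin. It also gives the following model for the pair $(\rp{2},\R A)$. For each strip, take the closures of the four real quadrants in the toric surface of the strip, with the curve defined by the truncation. In each quadrant, glue these pieces along the horizontal sides. Glue the four resulting copies of $\Delta$ along the sides which correspond to the two axes and to the line at infinity. Finally, contract the copies of the side $[(6,0),(0,3)]$ to the origin.

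In this model, the bricks are the arcs into which the curve cuts the rows, and the sign of a brick is the sign of $f_t$. Each piece is swept out by the segments $x=\mathrm{const}$, which join the row $i$ to the row $i+1$, and by their limits on the lateral sides. The equation of the curve is linear in $y$. So a segment meets the curve at most once, and it does so at an interior point exactly when its ends lie on bricks of opposite signs.

Therefore, every point outside the curve is joined along its segment to a brick, without meeting the curve. If it is joined to two bricks, they are neighbors of the same sign. The gluings along the $x$-axis and along the line at infinity give the links of the second and third kinds. We obtain a locally constant map from the complement of the curve to the set of classes, and its fibers are connected. The three assertions are read on the same model, the last one along the contracted side.
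\end{proof}

\subsection{Three tangent branches}

Let $f$ be a real polynomial of degree $d\geq 6$ of the form
\begin{equation}\label{eq:j10}
f=c\,(y-\lambda_1x^2)(y-\lambda_2x^2)(y-\lambda_3x^2)+\sum_{i+2j>6}f_{ij}x^iy^j,
\end{equation}
where $c\neq 0$ and $\lambda_1>\lambda_2>\lambda_3$. The curve $f=0$ has three real branches at the origin. Denote by $r_j$ and $\ell_j$ the right and left halves of the branch $y\approx\lambda_jx^2$. The smoothings of this singular point, of type $J_{10}^-$, were classified by Viro. We need three of them.

\begin{Proposition}[\cite{Vi90}, \S 3.3]\label{prop:j10}
Assume that the origin is the only real singular point of the projective curve $f=0$, and let $(\alpha,\beta)\in\{(4,0),(1,1),(0,4)\}$. There is a smooth real curve of degree $d$ whose real part is obtained from that of $f=0$, up to isotopy, by replacing its intersection with a small disc around the origin with
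\begin{itemize}
\item three disjoint arcs, joining $\ell_1$ to $\ell_2$, $r_1$ to $\ell_3$, and $r_2$ to $r_3$,
\item $\alpha$ empty ovals between the first and the second arc,
\item $\beta$ empty ovals between the second and the third arc.
\end{itemize}
\end{Proposition}

\section{Singular Harnack curves}\label{sec:harnack}

\subsection{Two curves and their regions}

We place the non-zero roots of the polynomials $u_i$ as follows:
\begin{itemize}
\item in $(-2,-1)$ if $i$ is odd,
\item in $(1,2)$ if $i$ is even and $i\geq 8$,
\item in $(5,6)$ if $i$ is even and $i\leq 6$.
\end{itemize}
For a small fixed $t$, the polynomial \eqref{eq:ft} defines a curve $A_k$. When $k\geq 5$, we define a second curve $A'_k$ in the same way, except that two of the seven roots of $u_7$ are taken in $(3,4)$.

We refer to these four intervals of length $1$ as windows. For both curves, counting the roots lying to the right of a given point shows that
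\begin{equation}\label{eq:pos}
\begin{array}{c}
u_i>0 \text{ on } (-1,0),\ (0,1) \text{ and } (6,+\infty),\\
\text{and on every window containing a root of } u_{i-1} \text{ or } u_{i+1}.
\end{array}
\end{equation}

Two bricks will play a special role. Let $\rho^-$ be the largest negative root of $u_{d-1}$, let $\rho^+$ be the smallest positive root of $u_{d-2}$, and put
\[
E^-=\big(d-1,(\rho^-,0),-\big),\qquad E^+=\big(d-2,(0,\rho^+),-\big).
\]
We call a region a leaf if it is adjacent to only one region.

\begin{Lemma}\label{lem:regions}
The regions of $A_k$ are
\begin{itemize}
\item a positive non-orientable region $\Omega$, and $a-4$ leaves adjacent to $\Omega$,
\item a negative region $N$ adjacent to $\Omega$, and $b$ leaves adjacent to $N$.
\end{itemize}
The regions of $A'_k$ are
\begin{itemize}
\item a positive non-orientable region $\Omega$, and $a-5$ leaves adjacent to $\Omega$,
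\item a negative region $N$ adjacent to $\Omega$, and $b-3$ leaves adjacent to $N$,
\item a negative region $N'$ adjacent to $\Omega$, and $3$ leaves adjacent to $N'$.
\end{itemize}
In both cases, $E^-$ is one of the leaves adjacent to $\Omega$ and $E^+$ is one of the leaves adjacent to $N$.
\end{Lemma}

\begin{proof}
We use Proposition \ref{prop:brick}. Call an interval, and the two bricks that it carries, short if its ends are two roots in the same window, and long otherwise. A long interval is either the interval of an odd row which is unbounded on the left, where $u_i<0$, or it contains one of $(-1,0)$, $(0,1)$ and $(6,+\infty)$, and then $u_i>0$ on it.

\medskip
\noindent\emph{The short bricks.} Let $(i,I,\epsilon)$ be short, with $i<d$. By \eqref{eq:pos}, it has exactly two neighbors. They are long and have sign $\epsilon^{i+1}$. If $\epsilon u_i>0$ on $I$, the brick is linked to both. If $\epsilon u_i<0$ on $I$, it forms a class by itself, and we say that it is isolated. So each short interval in a row $i<d$ carries exactly one isolated brick. In the row $d$, the two bricks carried by a short interval are linked together, and one of them is linked to its only neighbor.

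The odd rows of $A_k$ contain
\[
\sum_{i \text{ odd}}(i-m_i-1)=k(k-1)-4
\]
short intervals. Those of $A'_k$ contain one less. The corresponding isolated bricks are negative.

An even row $i$, with $2\leq i\leq d-2$, contains $(i-m_i)/2$ short intervals on which $u_i<0$. Each of them carries a negative isolated upper brick. It also contains $(i-m_i)/2-1$ short intervals on which $u_i>0$. Each of them carries a positive isolated lower brick. Summing over $i$, we find $k(k-1)/2-1$ bricks of the first kind and $b-1$ of the second.

Altogether, there are $a-5$ negative isolated short bricks for $A_k$ and $a-6$ for $A'_k$, and there are $b-1$ positive ones for both curves. Every other short brick is in the class of a long brick.

\medskip
\noindent\emph{The bricks $E^\pm$.} The brick $E^-$ is negative, and its two neighbors are long and positive. The brick $E^+$ is positive. Its two neighbors are the lower bricks over $(0,1)$ in the rows $d-3$ and $d-1$, which are long and negative. Hence each of $E^\pm$ forms a class by itself.

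\medskip
\noindent\emph{The other positive long bricks.} By \eqref{eq:pos}, the upper bricks over $(-1,0)$ form a chain of links from the row $0$ to the row $d$. The same holds over $(0,1)$ and over $(6,+\infty)$. The three chains start at the same brick, so all the positive long upper bricks lie in one class $\Omega$. A positive long lower brick other than $E^+$ is unbounded or lies in the row $d$. It is then linked to a positive long upper brick, and so belongs to $\Omega$.

Let $I$ and $I'$ be the intervals of the row $d$ which are unbounded on the right and on the left. The bricks $(d,I,+)$ and $(d,I',+)$ are joined by links of the first kind. They are also joined through $(d,I',-)$, by a link of the third kind and a link of the second kind. Thus $\Omega$ contains a loop which crosses the line at infinity once, and $\Omega$ is non-orientable.

\medskip
\noindent\emph{The other negative long bricks.} They lie in the odd rows. For $i$ odd, let $R_i$ be the lower brick which is unbounded on the right. The only negative long upper brick of the row $i$ is linked to $R_i$. In the case of $A'_k$, there is one more brick, namely the lower brick $R'_7$ of the row $7$ whose interval contains $[-1,3]$.

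No two of these bricks are neighbors. So the remaining connections between them go through the negative short lower bricks of the even rows $i$, with $2\leq i\leq d-2$. Each such row contains at least one of them. It connects the two lower bricks of the rows $i-1$ and $i+1$ which lie over the window of $u_i$. For $A_k$, we get a single class
\[
N\supset\{R_1,R_3,\ldots,R_{d-1}\}.
\]
For $A'_k$, the window of $u_6$ lies in the interval of $R_7$ and the window of $u_8$ lies in that of $R'_7$. We get two classes
\[
N'\supset\{R_1,R_3,R_5,R_7\},\qquad N\supset\{R'_7,R_9,\ldots,R_{d-1}\}.
\]

\medskip
\noindent\emph{Adjacencies.} The neighbors of $E^-$ and of the negative isolated short bricks lie in $\Omega$. This gives $a-4$ leaves for $A_k$ and $a-5$ for $A'_k$. The neighbors of $E^+$ lie in $N$; for $A'_k$, we use here that $d-3\geq 7$. The neighbors of the positive isolated short bricks also lie in $N$, except for the rows $4$ and $6$ of $A'_k$, where they lie in $N'$. These two rows contain $1+2=3$ such bricks. Finally, each $R_i$ has a neighbor in $\Omega$, namely the lower brick of the row $i+1$ which is unbounded on the right.
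\end{proof}

\subsection{Smoothing the singular point}

\begin{Proposition}\label{prop:schemes}
Let $(\alpha,\beta)\in\{(4,0),(1,1),(0,4)\}$. Then
\[
\sch{(a-4+\alpha)\sqcup 1\sch{b+\beta}}
\]
is a scheme of degree $2k$ for every $k\geq 4$, and
\[
\sch{(a-5+\alpha)\sqcup 1\sch{3}\sqcup 1\sch{b-3+\beta}}
\]
is a scheme of degree $2k$ for every $k\geq 5$.
\end{Proposition}

\begin{proof}
For both $A_k$ and $A'_k$, the truncation of $f_t$ to the side $[(6,0),(0,3)]$ is
\[
c_0x^6+c_1x^4y+c_2x^2y^2+c_3y^3,
\]
where $c_j$ is $t^{(d-j)^2}$ times a constant, which is positive by \eqref{eq:pos}. For small $t$, the polynomial $\sum c_j\lambda^j$ has three distinct negative roots $\lambda_j\sim -c_{j-1}/c_j$. So $f_t$ is of the form \eqref{eq:j10}.

We apply the third assertion of Proposition \ref{prop:brick} to the rows $d,\ldots,d-3$. In the two upper quadrants, the four bricks lie in $\Omega$. In the quadrant $\{x>0,\ y<0\}$, their classes are $\Omega,N,E^+,N$. In the quadrant $\{x<0,\ y<0\}$, they are $\Omega,E^-,\Omega,N$. Turning clockwise around the origin, we therefore meet the regions and the half-branches in the order
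\[
\Omega,\ r_1,\ N,\ r_2,\ E^+,\ r_3,\ N,\ \ell_3,\ \Omega,\ \ell_2,\ E^-,\ \ell_1.
\]

Now apply Proposition \ref{prop:j10}. The first arc closes $E^-$ and the third one closes $E^+$. On one side of the second arc, two sectors of $\Omega$ are joined, and on the other side, two sectors of $N$ are joined. Thus no two distinct regions are merged, and the adjacencies of Lemma \ref{lem:regions} are unchanged. The region $\Omega$ remains non-orientable. The new ovals give $\alpha$ more leaves adjacent to $\Omega$ and $\beta$ more leaves adjacent to $N$. The resulting rooted trees are those of the two schemes in the statement.
\end{proof}

\begin{Remark}
For $(\alpha,\beta)=(4,0)$, the first scheme is Harnack's.
\end{Remark}

\section{Doubling}\label{sec:double}

In this section, $C=\{f=0\}$ is a smooth real curve of even degree $d$ with $\R C\neq\emptyset$. Recall that a real form of even degree has a well-defined sign at each point of $\rp{2}$.

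\subsection{Prescribing signs on the ovals}

The proof of the next lemma uses the duality between linear relations among points and residues. This duality is also the basis of the work of Kummer and Shaw (\cite{KS}) and of Orevkov (\cite{Or21}) on curves of type I.

\begin{Lemma}\label{lem:signs}
Choose a sign $\epsilon_O$ for each oval $O$ of $C$. There is a real form $h$ of degree $2d$ such that $\epsilon_O h>0$ on $O$ for every $O$, and such that $\{h=0\}$ meets $C$ transversally.
\end{Lemma}

\begin{proof}
Let $q$ be a positive definite quadratic form, and let $V$ be the space of the functions $h/q^d$, where $h$ is a real form of degree $2d$. Consider the compact subset of $V^\ast$ made of the functionals $\phi\mapsto\epsilon_O\phi(z)$, where $O$ is an oval and $z\in O$. If its convex hull does not contain $0$, a separating hyperplane gives a form $h$ with the required signs. The sign conditions are open, so Bertini's theorem allows us to make $\{h=0\}$ transverse to $C$.

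Suppose on the contrary that the convex hull contains $0$. There are then distinct points $z_1,\ldots,z_m\in\R C$, with $m\geq 1$, and non-zero real numbers $c_1,\ldots,c_m$ such that
\begin{equation}\label{eq:rel}
\sum_j c_j\,\phi(z_j)=0\quad\text{for all }\phi\in V,
\end{equation}
where $c_j$ has the sign $\epsilon_O$ if $z_j\in O$.

Let $D$ be the divisor cut on $C$ by $q^d$. It is effective, has degree $2d^2$ and contains no real point. Since $C$ is a plane curve, the restriction $V\otimes\C\rightarrow H^0(C,\OO(D))$ is surjective. Put $Z=z_1+\cdots+z_m$ and consider the residue sequence
\[
0\rightarrow K_C(-D)\rightarrow K_C(Z-D)\rightarrow\bigoplus_j\C_{z_j}\rightarrow 0.
\]
By Serre duality, \eqref{eq:rel} says that $(c_j)$ is mapped to $0$ in $H^1(C,K_C(-D))$. So there is a meromorphic $1$-form $\omega$ which vanishes on $D$ and whose only poles are simple poles at the points $z_j$, with residues $c_j$. Averaging it with its conjugate, we may assume that $\omega$ is real.

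On an oval containing $m_O\geq 1$ of the poles, write $\omega=\psi(\theta)\,d\theta$ for a real-analytic parameter $\theta$. All the residues on this oval have the same sign. Hence $\psi$ has infinite limits of opposite signs at the two ends of each of the $m_O$ arcs between consecutive poles, and it vanishes on each of them. It follows that $\omega$ has $m$ poles and at least $m+2d^2$ zeros. This contradicts $\deg K_C=d(d-3)$.
\end{proof}

\subsection{Perturbing a double curve}

\begin{Proposition}\label{prop:double}
Let $R$ be a union of ovals of $C$ and let $S$ be its scheme. There is a smooth real curve of degree $2d$ with scheme $2S$, which is of type II if $C\setminus R$ is connected and of type I otherwise.
\end{Proposition}

\begin{proof}
Take $h$ as in Lemma \ref{lem:signs}, positive on $R$ and negative on the other ovals. In the total space of $\OO_{\cp{2}}(d)$, with tautological section $w$, consider the compact curves
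\[
\Gamma_s=\{f=sw,\ w^2=h\},\qquad s\in\R.
\]
Since $\{h=0\}$ is transverse to $C$, the two equations have independent differentials along $\Gamma_0$. For small $s$, the curve $\Gamma_s$ is therefore smooth, and it is diffeomorphic to $\Gamma_0$ by a map commuting with the complex conjugation.

The projection $\pi:\Gamma_0\rightarrow C$ is a double covering branched at $2d^2$ points. By the choice of the signs, we have $\R\Gamma_0=\pi^{-1}(R)$. Hence $\Gamma_0\setminus\R\Gamma_0$ is a double covering of $C\setminus R$ with at least one branch point. It is connected if and only if $C\setminus R$ is connected.

For $s\neq 0$, the projection identifies $\Gamma_s$ with the plane curve $f^2=s^2h$, of degree $2d$. When $s$ is small, its real part consists of the two curves $f=\pm s\sqrt{h}$ near each oval of $R$, one on either side of that oval. Its scheme is $2S$.
\end{proof}

\section{Proof of Theorems \ref{thm:main1} and \ref{thm:main2}}\label{sec:proofs}

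\subsection{The schemes $S_k$ and $S'_k$}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
For $k\geq 4$, the scheme $S_k$ is the first scheme of Proposition \ref{prop:schemes} with $(\alpha,\beta)=(1,1)$. For $k\geq 5$, the scheme $S'_k$ is the second one with $(\alpha,\beta)=(0,4)$. The remaining scheme
\[
S'_4=\sch{13\sqcup 1\sch{3}\sqcup 1\sch{4}}
\]
is one of the schemes with $22$ ovals known to be realized by algebraic curves of degree $8$ (see \cite{Vi90} and the table in \cite{Or02}).

The scheme $S_k$ has $p=a-2$ even ovals and $n=b+1$ odd ovals. By \eqref{eq:ab},
\[
p+n=M-2,\qquad p-n=k^2-4\equiv k^2+4\pmod 8.
\]
So $S_k$ is of type I by Proposition \ref{prop:cong}.

Finally, erase from the summand $1\sch{3}$ of $S'_k$ the outer oval and one of the three inner ovals. The two remaining ones are added to the $a-5$ outer empty ovals, and we obtain $S_k$.
\end{proof}

\subsection{Doubles}

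\begin{proof}[Proof of Theorem \ref{thm:main2}]
By assumption, there is a curve $C$ of degree $d$ and a union of ovals $R\subsetneq\R C$ with scheme $S$. If $C$ is of type II, then $C\setminus\R C$ is connected and dense in $C\setminus R$. If $C$ is of type I, the two halves of $C\setminus\R C$ are joined along any oval which is not in $R$. In both cases, $C\setminus R$ is connected, and Proposition \ref{prop:double} gives the required curve.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sat}]
A curve of type II is given by Theorems \ref{thm:main1} and \ref{thm:main2}. For a curve of type I, apply Proposition \ref{prop:double} to a curve $C$ realizing $S_k$ and to $R=\R C$.
\end{proof}

\subsection{About Conjecture \ref{conj:rokhlin}}\label{sec:conj}

One of the two ovals added to $S_k$ surrounds ovals of $S_k$, and this cannot be avoided. Indeed, suppose that no added oval surrounds an oval of $S_k$. One new oval would change $p-n$ by $\pm1$, and two would change it by $0$ or $\pm 2$. Both cases contradict Proposition \ref{prop:cong}. Our examples therefore leave open the following weak form of the conjecture.

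\begin{Question}
Can a scheme of type I be enlarged, in the same degree, by adding only empty ovals?
\end{Question}

The congruences that we use have no direct analogue in odd degree, where we do not know whether Conjecture \ref{conj:rokhlin} holds. In even degree, Proposition \ref{prop:double} and Theorem \ref{thm:main2} show that a scheme whose double is of type I is itself both of type I and maximal. We may ask for the converse.

\begin{Question}
Is the double of a maximal scheme of type I and of even degree always of type I?
\end{Question}

\end{document}
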